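\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\bb}{\mathbf b}

\title{Yau's lower bound on nodal sets\\ fails for H\"older metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Yau conjectured, and Logunov proved for smooth metrics, that the nodal set of a Laplacian eigenfunction has measure at least $c\lambda^{1/2}$. We show that this is false for H\"older continuous metrics. It fails for a generic $C^\alpha$ metric on every closed manifold of dimension $n\ge4$ if $\alpha\le 1/8$, and for every $\alpha<1$ once $n$ is large. The nodal measure can even tend to zero. For $n\geq5$ we find the optimal exponent: the elementary heat flow bound $\lambda^{(1-n)/2}$, valid for all measurable metrics, cannot be improved by any power in the class of H\"older metrics.
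\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected $n$-dimensional manifold with a Riemannian metric $g$, let $u\not\equiv0$ be a real solution of
$$-\Delta_g u=\lambda u,\qquad \lambda>0,$$
and let $Z=\{u=0\}$. Yau \cite{yau} conjectured that $\Hn(Z)\sim\lambda^{1/2}$ if $g$ is smooth, and Donnelly \& Fefferman \cite{df} proved this for analytic $g$. The upper bound was recently proved on smooth surfaces \cite{o1} and disproved in higher dimensions \cite{o2}. The lower bound goes back to Br\"uning \cite{b} for $n=2$. In general dimension, Colding \& Minicozzi \cite{cm} obtained
$$\Hn(Z)\gtrsim\lambda^{\frac{3-n}{4}},$$
Sogge \& Zelditch \cite{sz} gave another proof, and Steinerberger \cite{st} derived the same estimate from the heat flow. The smooth case was then settled.

\begin{thm}[Logunov \cite{log}] If $g$ is smooth, then $\Hn(Z)\gtrsim\lambda^{1/2}$.
\end{thm}

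The local estimate behind this theorem is formulated for Lipschitz coefficients in \cite{lm}; for harmonic functions it has been sharpened by Wang \cite{wang}. These arguments rest on quantitative unique continuation, which is lost below the Lipschitz class \cite{plis,miller,fil}. It is not clear that the lower bound should be lost with it. Zeros remain dense at the scale $\lambda^{-1/2}$ for every uniformly elliptic metric, and the counterexamples to unique continuation have very \emph{large} zero sets. Steinerberger expected his method to extend to more general diffusions, and he proposed conjectures on the heat content that would give $\lambda^{1/2}$ by diffusion arguments alone. Weaker lower bounds are known in some non-smooth settings \cite{cf,lwy}.

We show that Yau's lower bound fails for H\"older metrics in every dimension $n\ge4$, and that no H\"older exponent below $1$ suffices in all dimensions. For $n\ge5$ we also determine the power of $\lambda$ that replaces $\lambda^{1/2}$.

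\section{Idea and statement of results}

\subsection{The main idea.} Write $k=\lambda^{1/2}$. A solution of $(\Delta+\lambda)b=0$ cannot stay positive over many wavelengths. However, if we allow point sinks at mutual distance $\ell\ll1/k$, there is a solution that is close to $1$ except near the sinks, and its total variation is only $k^2\ell\ll k$. We hide the sinks inside a tree of thin tubes. In the tubes a second solution is exponentially larger than $b$, so the sinks become negligible errors, which a tiny change of the metric removes.

The second solution grows along the tubes towards the root and drops by a factor $e^{-D}$ across their walls. A tube of length $\ell$ can have width about $\ell/D$. Its wall then carries about $D$ nodal sheets of total measure
$$D\cdot\ell\,(\ell/D)^{n-2}=\ell^{n-1}D^{3-n},$$
which is small for $n\ge4$ and large $D$. For a smooth metric the three balls inequality forbids such a wall. We show that a H\"older-small perturbation allows it, for an arbitrary tree.

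\subsection{Bounds on nodal sets.} Let $\mathcal G^\alpha$, $0<\alpha<1$, be the set of metrics on $M$ that are $C^\alpha$-limits of smooth metrics. It is an open subset of a Banach space, and it contains every metric with a larger H\"older exponent. \emph{Generic} refers to a dense $G_\delta$ subset, and eigenfunctions are weak solutions. Put
$$\theta=\frac{1-\alpha}{1+3\alpha},\qquad \gamma=(n-2)\theta^2+\frac{n-3}{n-1}\,\theta-1 .$$

\begin{theorem}\label{t1} Let $n\ge4$ and suppose $\gamma>0$. A generic metric in $\mathcal G^\alpha$ has a sequence of eigenfunctions with $\lambda\to\infty$ and
$$\Hn(Z)\le\lambda^{\frac{1-\gamma}{2}+o(1)}.$$
\end{theorem}

We have $\gamma>0$ for all $n\ge4$ if $\alpha\le1/8$, and for any $\alpha<1$ if $n\ge2+\theta^{-2}$. The nodal measure tends to zero when $\gamma>1$. This happens for every $n\ge4$ if $\alpha$ is small, and for any $\alpha<1$ if $n\ge 2+2\theta^{-2}$. The nodal sets in our examples are $C^1$ hypersurfaces on which $\nabla u\neq0$.

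\subsection{The optimal exponent.} A sphere of radius $\lambda^{-1/2}$ has measure $\sim\lambda^{(1-n)/2}$. The entire nodal set can be almost this small.

\begin{theorem}\label{t2} For every bounded, measurable, uniformly positive metric,
$$\Hn(Z)\gtrsim\lambda^{\frac{1-n}{2}}.$$
If $n\ge5$ and $\varepsilon>0$, there is $\alpha>0$ such that a generic metric in $\mathcal G^\alpha$ has a sequence of eigenfunctions with $\lambda\to\infty$ and
$$\Hn(Z)\le\lambda^{\frac{1-n}{2}+\varepsilon}.$$
\end{theorem}

The first statement is the familiar Faber--Krahn bound; the second is new. In particular, the bound $\lambda^{(3-n)/4}$ of \cite{cm,sz,st} also fails for H\"older metrics when $n\ge5$.

\subsection{Related constructions.} The general scheme is that of the counterexamples to Yau's \emph{upper} bound in \cite{o2}: a weight satisfying a Hessian inequality, complex waves below it, a Gaussian superposition, a correction of the metric, and a perturbation making the eigenvalue simple. Lemmas \ref{wave} and \ref{simple} are versions of steps there, and Proposition \ref{exact} replaces the dimension-specific corrections of that paper. The waves go back to H\"ormander \cite{hor}; see also \cite{dsz}. Changing the decay rate of a solution with H\"older-small coefficients is the idea of Pli\'s \cite{plis} and Miller \cite{miller}. Our sinks are a form of the crushed ice effect \cite{rt}, and we use correctors as in \cite{evans}. The new ingredients are the localization to an arbitrary tree (Proposition \ref{local}) and its use to conceal the sinks.

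\subsection{Open questions.} We obtain nothing for $n=3$, we do not know the optimal exponent for $n=4$, and we do not claim that the range of $\alpha$ is optimal. These points are discussed in the last section.

Implicit constants in $\lesssim$ and $\sim$ never depend on $\lambda$.

\section{Proof of Theorem 1}

\subsection{Definitions.} Fix a smooth metric $g_0$ that is Euclidean near a point $x_0$. Distances, balls and $C^j$ norms refer to $g_0$, and $r$ is the distance to $x_0$. We construct a sequence of smooth metrics $g$ converging to $g_0$ in $C^\alpha$, and numbers $k=\lambda^{1/2}\to\infty$. We write $\Delta=\Delta_g$. All statements are for large $k$.

A smooth function or tensor $f$ is \emph{tame relative to} $E>0$ if $|\nabla^jf|\le k^{C_j}E$ for all $j\ge0$, and \emph{tame} if this holds with $E=1$. A \emph{quasimode} consists, for every $N$, of a map $\Psi:M\to\mathbb R^d\setminus\{0\}$ with $d\le k^C$ that is tame relative to $|\Psi|$ and satisfies
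$$|(\Delta+\lambda)\Psi|\le k^{-N}|\Psi|.$$
The exponents $C,C_j$ must not depend on $N$; the threshold for $k$ may depend on $N$ and $j$. A complex component counts as two real ones.

\subsection{From quasimodes to eigenfunctions.}

\begin{proposition}\label{exact} Let $g$ be tame and let $\Psi$ be a quasimode, with $N$ fixed and large enough. There are a smooth metric $g'$ with $\|g'-g\|_{C^1}\le1/k$ and a $g'$-eigenfunction with eigenvalue $\lambda$ that has $0$ as a regular value and satisfies
$$\Hn(Z)\lesssim\int_M|\nabla\Theta|,\qquad \Theta=\Psi/|\Psi|.$$
\end{proposition}

\begin{proof} \emph{Step 1: a real function.} Let $a$ be a standard Gaussian vector in $\mathbb R^d$ and $U=a\cdot\Theta$. Since $U(x)$ has variance $1$, it is independent of $\nabla U(x)$, and the Kac--Rice formula gives $\mathbb E\,\Hn(\{U=0\})\lesssim\int|\nabla\Theta|$.

We use Yomdin's quantitative Sard theorem \cite{yom}: if $\|f\|_{C^{2n}}\le1$ on the unit ball and $0<\eta<1$, the values that $f$ takes on $\{|\nabla f|\le\eta\}$ are covered by $C\eta^{-1/2}$ intervals of length $\eta$. Cover $M$ by $k^C$ balls, on each of which $e\cdot\Theta\ge1/2$ for some unit vector $e$. On such a ball write $a=a'+te$ with $a'\perp e$, so that
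$$U=(e\cdot\Theta)(t+f),\qquad f=\frac{a'\cdot\Theta}{e\cdot\Theta}.$$
If $|a'|\le2\sqrt d$, then $f$ is tame. By Yomdin's theorem, the $t$ for which $|U|+|\nabla U|\le\eta$ somewhere in the ball form a set of measure at most $k^C\eta^{1/2}$. Hence we can fix $a$ with
\begin{equation}\label{nondeg}
|a|\le2\sqrt d,\qquad |U|+|\nabla U|\ge k^{-C},\qquad \Hn(\{U=0\})\lesssim\int|\nabla\Theta|.
\end{equation}
Put $E=|\Psi|$, $u=EU$ and $f=(\Delta+\lambda)u$. Then $u$ is tame relative to $E$ and $|f|\le k^{C-N}E$. By interpolation, $|\nabla^jf|\le k^{C_j-N/2}E$.

\emph{Step 2: moving the error off the critical set.} Let $q=|\nabla u|_g^2/E^2$, and let $\eta$ be a large negative power of $k$, independent of $N$. Where $q\le\eta^2$, \eqref{nondeg} gives $|u|\ge k^{-C}E$. There $|\Delta u|\ge k^{-C}E$, and Bochner's formula yields
$$\Delta q\ge k^{-C},\qquad|\nabla q|\le k^C\eta,$$
with $C$ independent of $\eta$. Take a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi(t)=1-t$ for $t\le1/2$ and $\chi(t)=0$ for $t\ge1$. Put $\Gamma=E\,(1+\chi(q/\eta^2))$. On $\{q\le\eta^2/2\}$,
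$$-\Delta\Gamma\ge(k^{-C}\eta^{-2}-k^C\eta^{-1})E\ge(\lambda+1)\Gamma.$$
So there is a tame $V\ge0$, vanishing on $\{q\le\eta^2/4\}$, with $(-\Delta-\lambda+V)\Gamma\ge\Gamma$ on all of $M$. By the maximum principle, the equation
$$(-\Delta-\lambda+V)v=f$$
has a solution with $|v|\le k^{C-N}E$. Schauder estimates on balls of radius $k^{-C}$ give $|\nabla^jv|\le k^{C_j-N/2}E$. Since $(\Delta+\lambda)(u+v)=Vv$, the function $u'=u+v-Vv/\lambda$ and the vector field $Y=\nabla(Vv)/\lambda$ satisfy
$$\operatorname{div}(\nabla u'+Y)=-\lambda u'.$$
Moreover $|\nabla u'|\ge\eta E/4$ on the support of $Y$.

\emph{Step 3: the metric.} With $\xi=\nabla u'$, put
$$B=\frac{Y\otimes\xi+\xi\otimes Y}{|\xi|^2}-\frac{\langle Y,\xi\rangle\,\xi\otimes\xi}{|\xi|^4},$$
so that $B\xi=Y$. Let $\Pi$ be the projection onto $\xi^\perp$, and choose the small function $t$ so that $A=I+B+t\Pi$ has determinant $1$. Then $A$ is smooth and equals $I$ off the support of $Y$. The metric $g'=g(A^{-1}\cdot,\cdot)$ has the same volume form as $g$, and $\Delta_{g'}u'=\operatorname{div}(\nabla u'+Y)=-\lambda u'$.

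Both $\|g'-g\|_{C^1}$ and $\|u'/E-U\|_{C^2}$ are at most $k^{C-N/2}$. By \eqref{nondeg}, for large $N$ the zero set of $u'$ is a regular normal graph over that of $U$, with at most twice its measure.
\end{proof}

\subsection{Waves below a weight.} We write $g_E$ for the Euclidean metric.

\begin{lemma}\label{wave} On the unit ball of $\mathbb R^n$ let $g=g_E+\epsilon h$ and $f=\mathrm{const}+\nu\cdot x+\epsilon\varphi$, where $|\nu|=1$, $\epsilon\to0$, and $h,\varphi$ are bounded in every $C^j$. Let $P,k'>0$, $K^2=P^2+k'^2$ and $s=P^2/K^2$. Assume that $K\le k^C$, that $\epsilon sP\ge k^c$, and that at the origin
\begin{equation}\label{bracket}
s\,\nabla_g^2f(\nu,\nu)+\max_{\xi\perp\nu,\ |\xi|=1}\nabla_g^2f(\xi,\xi)\gtrsim\epsilon .
\end{equation}
Then for every $N$ there is a smooth complex function $\phi$, supported in $\{|x|\le o(1)\}$, with
$$|\phi|\le2e^{Pf},\qquad|\nabla^j\phi|\lesssim K^j|\phi|+k^{-N}e^{Pf},\qquad|(\Delta_g+k'^2)\phi|\le k^{-N}e^{Pf},$$
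and with $|\phi|\ge e^{Pf}/2$ for $|x|\le1/K$.
\end{lemma}

\begin{proof} Pass to $g$-normal coordinates, which differ from the given ones by $O(\epsilon)$ in every $C^j$. Let $\eta=P\nabla f(0)$ and $G=P\nabla^2f(0)=O(\epsilon P)$. By \eqref{bracket} there is $\xi\perp\eta$ with $|\xi|^2=|\eta|^2+k'^2$ and
$$t:=\frac{G(\eta,\eta)+G(\xi,\xi)}{|\eta|^2+|\xi|^2}\sim\epsilon P.$$
The matrix $H_1=G-tI$ satisfies $H_1(\eta,\eta)+H_1(\xi,\xi)=0$. This is the compatibility condition for a real symmetric $H_2$ with $H_2\xi=H_1\eta$ and $H_2\eta=-H_1\xi$, and we can take $H_2=O(\epsilon K)$. For $\zeta=\eta+i\xi$ and $H=H_1+iH_2$ we get $\zeta\cdot\zeta=-k'^2$ and $H\zeta=0$.

The operator $K^{-1}\zeta\cdot\nabla$ maps homogeneous polynomials of degree $j$ onto those of degree $j-1$, with a bounded right inverse. So for any $N'$ we can successively choose homogeneous polynomials $\Phi_j$ with coefficients $O(\epsilon K)$ such that
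$$\Phi=Pf(0)+\zeta\cdot x+\tfrac12Hx\cdot x+\Phi_3+\dots+\Phi_{N'}$$
satisfies $g(\nabla\Phi,\nabla\Phi)+k'^2=O(K^2|x|^{N'})$. Next, consider the map sending a polynomial $a$ of degree $\le N'$ to the Taylor polynomial of degree $N'-1$ of
$$K^{-1}\big(2g(\nabla\Phi,\nabla a)+a\Delta_g\Phi+\Delta_ga\big).$$
It differs from $2K^{-1}\zeta\cdot\nabla$ by $O(\epsilon+1/K)=o(1)$, so its kernel contains some $a=1+o(1)$. Thus
$$(\Delta_g+k'^2)(ae^\Phi)=O(K^2|x|^{N'})\,e^\Phi.$$
Put $\varrho=\sqrt s\,k^{-c/4}$. For $|x|\le\varrho$,
$$\operatorname{Re}\Phi-Pf=-\tfrac t2|x|^2+O(\epsilon K|x|^3)=-(\tfrac12+o(1))\,t|x|^2.$$
Also $t\varrho^2\gtrsim k^{c/2}$, $K\varrho\to\infty$ and $t/K^2\to0$. Cut off $ae^\Phi$ in $\varrho/2\le|x|\le\varrho$ and take $N'$ large.
\end{proof}

\subsection{A metric that serves all directions.} For $g=g_E+\epsilon h$ and $f=\nu\cdot x+\epsilon\varphi$ we have $\nabla_g^2f(X,X)=\epsilon Q(X)+O(\epsilon^2)$, where
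$$Q(X)=\partial_X^2\varphi+\tfrac12\partial_\nu h(X,X)-\partial_Xh(X,\nu).$$
Let $\widehat Q$ be $sQ(\nu)$ plus the maximum of $Q(\xi)$ over unit vectors $\xi\perp\nu$. Let $\overline Q\le\widehat Q$ be the same expression with the average in place of the maximum.

\begin{lemma}\label{bump} There are a smooth symmetric tensor $h_*$ supported in the ball $B_{1/2}$ and $c_1>0$ with the following property. Let $h$ be a sum of rotated and translated copies of $h_*$ with $1$-separated centers, and let $|\nu|=1$ and $1/3\le s\le1$. Then there is $\varphi$, bounded in every $C^j$ uniformly in these choices, such that $\widehat Q\ge c_1$ within distance $10$ of every center.
\end{lemma}

\begin{proof} The contribution of $\varphi$ to $\overline Q$ is $\mathcal L\varphi$, where $\mathcal L=s\partial_\nu^2+\frac1{n-1}\Delta_{\nu^\perp}$ is uniformly elliptic. For orthonormal $e,e',e''$ put
$$H_e(t)=\cos t\,(e'\otimes e'-e''\otimes e'')+\sin t\,(e'\otimes e''+e''\otimes e').$$
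If $h=A^{-1}H_e(Ae\cdot x)$ and $\varphi=0$, then $\overline Q=q(Ae\cdot x)$, where $q$ is a linear combination of $\cos$ and $\sin$. Hence the choice
$$\varphi_e=\frac{A^{-2}q(Ae\cdot x)}{s(e\cdot\nu)^2+\frac{1}{n-1}(1-(e\cdot\nu)^2)}$$
gives $\overline Q=0$. If $\nu=e$, then $q=0$ and $\widehat Q=1/2$ everywhere. So $\widehat Q\ge1/4$ whenever $\nu$ is within a fixed angle of $e$, independently of $A$.

Choose $e_1,\dots,e_I$ so that every $\nu$ is within this angle of some $e_i$. Choose cutoffs $\chi_i$ with disjoint supports in $B_{1/2}$ and $\chi_i=1$ on a ball $B^i$, and put
$$h_*=A^{-1}\sum_i\chi_iH_{e_i}(Ae_i\cdot x).$$
For a single copy, $\varphi=\sum\chi_i\varphi_{e_i}$ gives $\overline Q=O(1/A)$ everywhere and $\widehat Q\ge1/4$ on some $B^i$. Call this ball active, let $y$ be its center, and let
$$\psi=\exp\Big(-\frac{\Lambda}{400-|x-y|^2}\Big)\quad\text{for }|x-y|<20,\qquad\psi=0\quad\text{otherwise}.$$
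For large fixed $\Lambda$ we have $\mathcal L\psi\ge0$ outside the active ball, and $\mathcal L\psi\ge c$ if in addition $|x-y|\le11$.

Now sum $\varphi+t\psi$ over all copies. In an active ball, $\widehat Q\ge1/4-Ct$. At any other point within distance $10$ of a center, $\widehat Q\ge\overline Q\ge ct-C/A$. Choose $t$ small and then $A$ large.
\end{proof}

\subsection{Localized quasimodes.} Put $\beta=\frac{11}{10}\frac{\alpha}{1-\alpha}$ and $\delta=\frac1{20}\min(1,\frac\alpha{1-\alpha})$. To a small width $\omega$ we attach
$$\epsilon=\omega^\beta,\qquad\mu=\omega^{-1-\beta-\delta},\qquad p=\omega^{-1/\theta}.$$
The metric will oscillate with amplitude $\epsilon$ and frequency $\mu$, and the quasimode will decay at rate $p$. Since $1/\theta=1+\frac{4\alpha}{1-\alpha}$,
\begin{equation}\label{par}
\epsilon\mu^\alpha,\qquad\frac1{\epsilon\mu\omega},\qquad\frac{\mu}{\epsilon^{5/2}p}\qquad\text{are positive powers of }\omega .
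\end{equation}
Let $m\to\infty$ through the integers, and define $\omega_0$ and $p_0=\omega_0^{-1/\theta}$ by $\omega_0p_0=m$. A \emph{width function} is a smooth function $\omega$ on $M$ with
$$m^{-C}\le\omega\le\omega_0,\qquad|\nabla^j\omega|\lesssim\omega^{1-j},\qquad\omega=\omega_0\ \text{ for }r\le3\omega_0.$$
Then $\epsilon,\mu,p$ are functions on $M$. Let $S$ be the distance from $x_0$ in the metric $p^2g_0$. Since $|\nabla(\omega p)|\lesssim p$,
\begin{equation}\label{depth}
\omega p\lesssim S+m.
\end{equation}

\begin{proposition}\label{local} Let $n\ge4$. There are numbers $k=(1+o(1))p_0$, depending only on $m$, with the following property. For every width function there are a tame metric $g$ with $\|g-g_0\|_{C^\alpha}\to0$ and a quasimode $\Psi_0$ such that
$$|\nabla\Psi_0|\lesssim p|\Psi_0|,\qquad\big|\log|\Psi_0|+S\big|\le S/2+Cm.$$
\end{proposition}

\begin{proof} In Steps 1--3, $\epsilon$ and $\mu$ take their values at $\omega_0$. Put $\tau=\mu(r-\omega_0)$ and $\tau_1=\mu\omega_0$, so that $\tau=\tau_1$ is the sphere $r=2\omega_0$.

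\emph{Step 1: the metric near $x_0$.} The bundle of traceless symmetric $2$-tensors on the round sphere $(\mathbb S^{n-1},g_S)$ has rank $n(n-1)/2-1>n$. By transversality there is a smooth periodic family $H_1(t)$ of such tensors for which $\partial_tH_1$ vanishes nowhere on $\mathbb S^{n-1}\times\mathbb R$. Let $a\ge0$ be smooth and supported in $[0,7]$, with $a'>0$ on $(0,6]$. Let $\chi$ be a cutoff supported in $[4,\tau_1+1]$ and equal to $1$ on $[5,\tau_1]$. For $\tau\le\tau_1+6$ put
$$g=dr^2+r^2(g_S+\epsilon H),\qquad H=-a(\tau)g_S+\chi(\tau)H_1(A\tau).$$
For large fixed $A$, the tensor $\partial_\tau H$ has an eigenvalue $\le-c$ whenever $1\le\tau\le\tau_1$. Indeed, on $[1,6]$ its trace is negative, and on $[5,\tau_1]$ the traceless term $A\partial_tH_1$ dominates. For $\tau\ge\tau_1$ it is traceless.

\emph{Step 2: a trapped mode.} The ball $\{\tau<4\}$ is rotationally symmetric. Let $\lambda=k^2$ be its lowest Dirichlet eigenvalue among functions $v(r)Y$, where $Y$ is a spherical harmonic of degree $m$, and take $v>0$. With $\varrho=r\sqrt{1-\epsilon a}$, the function $w=\varrho^{(n-1)/2}v$ solves
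$$w''=(V-\lambda)w,\qquad V=\frac{m(m+n-2)}{\varrho^2}+\frac{(\varrho^{(n-1)/2})''}{\varrho^{(n-1)/2}}.$$
We have $V\ge m^2/r^2$ for $\tau\le0$. By \eqref{par}, $V=p_0^2(1+\epsilon a(\tau)+o(\epsilon))$ for $|\tau|\le4$. These bounds and a test function supported in $-1\le\tau\le0$ show that $\lambda=p_0^2(1+o(\epsilon))$. Since $w$ vanishes at both ends, Sturm comparison gives $c_0>0$ with
\begin{equation}\label{sturm}
v'/v\le-2c_0\sqrt\epsilon\,k\quad(\tfrac12\le\tau\le3),\qquad v'/v\ge c_0k\quad(0.1\le r/\omega_0\le0.8).
\end{equation}
By Harnack's inequality, $|v^{(j)}|\lesssim k^jv$ for $r\ge0.1\,\omega_0$ and $\tau\le3$. Let $\mathbf Y$ be an orthonormal basis of the harmonics of degree $m$, viewed as a vector and scaled so that $|\mathbf Y|\equiv1$.

\emph{Step 3: increasing the rate of decay.} Choose $\sigma(r)$ on $0\le\tau\le\tau_1+6$ as follows. For $\tau\le4$, let $\sigma'=c_0\sqrt\epsilon\,k$. Then let $\sigma'$ increase to the value $2k$ at $r=3\omega_0/2$, with $\sigma''/\sigma'\lesssim\omega_0^{-1}\log k=o(\epsilon\mu)$. After that let $\sigma''\le0$, with $\sigma''=-\epsilon\mu k$ for $\tau\ge\tau_1$. We can arrange that $|\partial_\tau^j\log\sigma'|\lesssim\epsilon$ for $j\ge1$. In particular $\sigma'=(2+o(1))k$ for $\tau\ge\tau_1$.

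At a point with $1\le\tau\le\tau_1+5$, rescale the coordinates by $\mu$ and put $P=\sigma'/\mu$, $k'=k/\mu$ and $f=-\sigma/P$. Then $\nu$ is radial, and
$$\nabla_g^2f(\nu,\nu)=-\frac{\sigma''}{\mu\sigma'},\qquad\nabla_g^2f(\xi,\xi)=-\frac\epsilon2\,\partial_\tau H(\xi,\xi)+o(\epsilon).$$
So \eqref{bracket} holds, by Step 1 if $\tau\le\tau_1$ and by the choice of $\sigma''$ if $\tau\ge\tau_1$. Also $\epsilon sP\gtrsim\epsilon^{5/2}k/\mu\ge k^c$. Lemma \ref{wave} gives a wave below $e^{-\sigma}$ centered at any such point.

\emph{Step 4: the rest of the manifold.} Take a maximal family of disjoint balls $B(z,1/\mu(z))$ in $\{\tau\ge\tau_1+6\}$. On each, add $\epsilon(z)h_*(\mu(z)\,\cdot)$ to $g_0$ in normal coordinates. This completes the definition of $g$. It is tame, and $\|g-g_0\|_{C^\alpha}\lesssim\sup\epsilon\mu^\alpha\to0$. Every point with $\tau\ge\tau_1+2$ is within $9/\mu$ of a center.

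Fix $y$ with $r(y)\ge\omega_0$. Evaluate $\epsilon,\mu,p$ at $y$, put $P=p/\mu$ and $k'=k/\mu$, and let $X$ be normal coordinates at $y$ rescaled by $\mu$. Then $s\in[1/3,1]$ and $\epsilon sP\ge k^c$. On bounded sets of $X$, in the region $\tau\ge\tau_1+1$, the rescaled metric is $g_E+\epsilon h+o(\epsilon)$ in every $C^j$, with $h$ as in Lemma \ref{bump}.

Let $y'$ be a point at distance $c\,\omega(y)$ from $y$ on a minimizing $p^2g_0$-geodesic from $x_0$ to $y$. Then $S\le S(y')+d_{p^2g_0}(y',\cdot)$, with equality at $y$, and the metric $p^2g_0$ has bounded geometry at the scale $\omega$. So there is a unit vector $\nu$ such that, for bounded $X$,
\begin{equation}\label{semi}
-S(x)\ge-S(y)+P\Big(\nu\cdot X-\frac{C|X|^2}{\mu\omega}\Big)=-S(y)+P\big(\nu\cdot X-o(\epsilon)\big).
\end{equation}
Let $\varphi$ be given by Lemma \ref{bump}, with $|\varphi|\le C_1$ and $C_1\ge1$. Put $c_2=c_1/8$, fix $L$ with $c_2L^2>16C_1$, and define
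$$F_y(x)=-S(y)+P\big(\nu\cdot X+\epsilon\varphi(X)-c_2\epsilon|X|^2\big),\qquad|X|\le L.$$
The function $F_y/P$ satisfies \eqref{bracket} at every point of its domain with $\tau\ge\tau_1+2$.

For $\tau(x)\ge\tau_1$, let $F(x)$ be the supremum of $F_y(x)$ over all $y$ for which it is defined. We have $F_x(x)\ge-S(x)-C_1\epsilon P$, while \eqref{semi} gives
$$F_y(x)\le-S(x)+\epsilon P\big(C_1+o(1)-c_2|X|^2\big).$$
Hence $|F+S|\lesssim\epsilon p/\mu$, and $F_y(x)\ge F(x)-1$ is possible only if $|X|\le L/2$. In particular $|\nabla F|\lesssim p$. Given $x$ with $\tau(x)\ge\tau_1+2$, choose such a $y$ and apply Lemma \ref{wave} to $F_y/P$ at $x$. The resulting wave is bounded by $2e^F$, has errors at most $k^{C-N}e^F$, and is $\gtrsim e^F$ in modulus within distance $c/p$ of $x$.

\emph{Step 5: assembling.} Normalize $\sigma$ and $v$ so that $\sigma=S$ at $\tau=\tau_1+7/2$ and $v=e^{-\sigma}$ at $\tau=2$. Let $\Psi_0$ consist of the following components:
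\begin{enumerate}
\item $v(\omega_0/2)e^{ikx_1}$, with $x_1$ a Euclidean coordinate, cut off in $0.6\le r/\omega_0\le0.7$;
\item $v\mathbf Y$, cut off in $0.3\le r/\omega_0\le0.4$ and in $5/2\le\tau\le3$;
\item the waves of Step 3, centered at a $k^{-C}$-net of $\{1\le\tau\le\tau_1+5\}$;
\item the waves of Step 4, centered at a $k^{-C}$-net of $\{\tau\ge\tau_1+2\}$.
\end{enumerate}
Their amplitudes are $v(\omega_0/2)$, $v$, $e^{-\sigma}$ and $e^F$. Wherever one family is cut off or ends, its amplitude is at most $e^{-k^c}$ times that of the neighbouring family. For the first two interfaces this follows from \eqref{sturm}. For the third it holds because $\sigma'=(2+o(1))k$, $S=p_0r$ and $F+S=o(k/\mu)$ there.

Thus $|\Psi_0|$ agrees with the largest amplitude present up to a factor $k^C$. It follows that $\Psi_0$ is a quasimode and that $|\nabla\Psi_0|\lesssim p|\Psi_0|$. The first three amplitudes are $e^{O(m)}$, and $S=O(m)$ on the supports of these families. Finally, $|F+S|=o(\omega p)=o(S+m)$ by \eqref{depth}.
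\end{proof}

\subsection{Sinks.} Given $\ell\ge k^{-C}$, take a maximal $\ell$-separated subset of $M$, and for each of its points $x$ a point $x'$ at distance $\ell/3$. Let $\mathcal X$ be the set of all the points $x$ and $x'$.

\begin{lemma}\label{sink} Let $g$ be tame with $\|g-g_0\|_{C^\alpha}\to0$. Let $\kappa\ge k$, $\kappa\ell\to0$ and $k^{-C}\le\ell'\le\ell/100$, and let $W>0$ satisfy $|\nabla\log W|\le\kappa$. There is a smooth map $\bb=\widetilde W\bb^*:M\to\mathbb R^2$, tame relative to $W$, such that $(\Delta+\lambda)\bb$ is supported within distance $\ell'$ of $\mathcal X$ and
$$\widetilde W\sim W,\qquad|\nabla\widetilde W|\lesssim\kappa W,\qquad|\bb^*|\ge\tfrac12,\qquad\int_B|\nabla\bb^*|\lesssim\kappa^2\ell\,|B|$$
for all balls $B$ of radius at least $\ell$. If $W$ is constant, then $\widetilde W=W$.
\end{lemma}

\begin{proof} Let $G_\Lambda=(\Lambda^2-\Delta)^{-1}$ for $\Lambda\geq1$. Aronson's Gaussian upper bound for the heat kernel \cite{ar} and the interior $C^{1,\alpha}$ estimate \cite[Theorem 8.32]{gt} give, with $d=d(x,y)$,
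\begin{equation}\label{green}
0\le G_\Lambda(x,y)\lesssim d^{2-n}e^{-c\Lambda d},\qquad|\nabla_xG_\Lambda|+|\nabla_yG_\Lambda|\lesssim d^{1-n}e^{-c\Lambda d}.
\end{equation}
Put $\widetilde W=(A\kappa)^2G_{A\kappa}W$ with $A$ a large constant. This is an average of $W$ against a probability kernel. By \eqref{green} and Jensen's inequality, $\widetilde W\sim W$, $|\nabla\widetilde W|\lesssim\kappa W$ and $|(\Delta+\lambda)\widetilde W|\lesssim\kappa^2W$.

Let $\mathcal V_x$ be the Voronoi cells of the $\ell$-separated set, and let $\phi_x$ be tame probability densities supported in $B(x,\ell')$. Define
$$\Pi f=\sum_x\Big(\int_{\mathcal V_x}f\Big)\phi_x,\qquad\|f\|=\sup_y\frac1{\ell^nW(y)}\int_{B(y,\ell)}|f|.$$
The function $f-\Pi f$ is a sum of pieces of mean zero, each supported in a ball of radius $\ell$. Suppose $\kappa\ll\Lambda\le1/\ell$. Applying the bound on $G_\Lambda$ to nearby pieces and the bound on $\nabla_yG_\Lambda$ to distant ones, we obtain
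$$\|G_\Lambda(I-\Pi)f\|\lesssim\ell\Lambda^{-1}\|f\|.$$
The bound on $\nabla_xG_\Lambda$ gives $\|\nabla G_\Lambda(I-\Pi)f\|\lesssim\Lambda^{-1}\|f\|$. Take $\Lambda=c/\ell$ with $c$ a small constant. Then $(\Lambda^2+\lambda)G_\Lambda(I-\Pi)$ has norm at most $1/2$, so we can solve
$$f=(\Delta+\lambda)\widetilde W+(\Lambda^2+\lambda)G_\Lambda(I-\Pi)f,\qquad\|f\|\lesssim\kappa^2.$$
With $w=G_\Lambda(I-\Pi)f$ and $b=\widetilde W+w$, we get
$$(\Delta+\lambda)b=\Pi f,\qquad\|w\|\lesssim\kappa^2\ell^2,\qquad\|\nabla w\|\lesssim\kappa^2\ell.$$
By elliptic regularity, $b$ is tame relative to $W$. At distance at least $\ell/10$ from the points $x$ we have $(\Delta+\lambda)w=O(\kappa^2W)$. The local maximum principle gives $|w|\lesssim\kappa^2\ell^2W$ there, and so $b\ge\widetilde W/2$.

Construct $b'$ in the same way with $\phi_x$ supported in $B(x',\ell')$, and put $\bb=(b,b')$. Every point of $M$ is at distance at least $\ell/6$ from one of the two families of sinks, so $|\bb|\ge\widetilde W/2$.
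\end{proof}

\subsection{Trees.} Let $U$ be either $M$ or a Euclidean ball centered at $x_0$, and let $R\geq\max(\omega_0,\ell)$ be its diameter. Choose a \emph{depth} $D\le k^C$ with
\begin{equation}\label{adm}
D\ge(Rk+\ell^{1-1/\theta})\log^3k.
\end{equation}
Put $\mathcal X_\ell=\mathcal X\cap U$. For $L=2\ell,4\ell,\dots$ let $\mathcal X_L$ be a maximal $L$-separated subset of $U$. We stop at the first $L>R$, where we take $\mathcal X_L=\{x_0\}$. Join each point of $\mathcal X_L$ to a nearest point of $\mathcal X_{2L}$ by a minimizing segment $T$, and put
$$L_T=L,\qquad w_T=(L\log^2k/D)^\theta.$$
By \eqref{adm}, $w_T\le\min(L,\omega_0)$. There are $O((R/L)^n)$ segments of level $L$, each of length at most $2L$. Hence
\begin{equation}\label{lateral}
\sum_TL_Tw_T^{n-2}\lesssim R^n\ell^{1-n}(\ell/D)^{\theta(n-2)}\log^{2n}k.
\end{equation}

Given finitely many such trees, let $D_{\max}$ be their largest depth. Add the \emph{root} $T_0=\{r\le4\omega_0\}$, with $L_{T_0}=w_{T_0}=\omega_0$. Define $\omega_{\min}$ by $\omega_{\min}^{1-1/\theta}=D_{\max}\log k$, and put
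$$\widetilde\omega=\max\Big(\omega_{\min},\ \max_T\big(w_T-d(\cdot,T)\big)\Big).$$
This function is $1$-Lipschitz, so a Whitney partition of unity gives a width function $\omega\sim\widetilde\omega$. Let $g$ and $\Psi_0$ be given by Proposition \ref{local}. We say that $x$ \emph{belongs to} $T$ if $\widetilde\omega(x)=w_T-d(x,T)$. We need two facts.

(a) \emph{For a tree of depth $D$, we have $|\Psi_0|\ge e^{-D/2}$ within distance $1/\max p$ of $\mathcal X\cap U$.} Indeed, a point of $\mathcal X\cap U$ is joined to $x_0$ by $O(\log k)$ segments, and $\int_Tp\lesssim D/\log^2k$ on each. So $S=o(D)$ there, and $m=o(D)$ by \eqref{adm}.

(b) \emph{Let $m\le D'\le D_{\max}$ and $\Omega=\{|\Psi_0|\ge k^{-C}e^{-D'}\}$. Every point of $\Omega$ belongs to some $T$, and}
$$\int_{\{x\in\Omega\ \text{belonging to }T\}}p\ \lesssim\ D'L_Tw_T^{n-2}.$$
Indeed, on $\Omega$ we have $S\lesssim D'$, so $\omega^{1-1/\theta}\lesssim D'$ by \eqref{depth}. This excludes $\widetilde\omega=\omega_{\min}$. The points belonging to $T$ with $\widetilde\omega\sim t$ occupy volume $O(L_Tw_T^{n-2}t)$, and $p\sim t^{-1/\theta}$ there. Now sum the geometric series over dyadic $t$ with $t^{1-1/\theta}\lesssim D'$.

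\subsection{Conclusion.} Take a single tree, with
$$U=M,\qquad\ell=k^{-1-\gamma},\qquad D=k^{1-\gamma+\theta(n-1)}.$$
Recall that $\omega_0\sim k^{-\theta}$. The exponent $\gamma$ was defined so that
\begin{equation}\label{balance}
k^2\ell=k^{1-\gamma},\qquad D\omega_0^{n-1}\sim k^{1-\gamma},\qquad D\ell^{1-n}(\ell/D)^{\theta(n-2)}=k^{1-\gamma}.
\end{equation}
Condition \eqref{adm} holds for two reasons. First, $\gamma<\theta(n-1)$. Second, the last identity shows that $((\ell/D)^\theta/\ell)^{n-2}=k^{1-\gamma}\ell/D$ is a negative power of $k$.

Apply Lemma \ref{sink} with $W=e^{-D}$, $\kappa=k$ and $\ell'=\min(\ell/100,1/\max p)$. It applies because $k\ell=k^{-\gamma}\to0$. Put $\Psi=(\Psi_0,\bb)$. The error $(\Delta+\lambda)\bb$ is at most $k^Ce^{-D}$, and by (a) it is supported where $|\Psi_0|\ge e^{-D/2}$. So $\Psi$ is a quasimode. Since $|\Psi|\ge W/2$,
$$|\nabla\Theta|\le\frac{|\nabla\Psi|}{|\Psi|}\lesssim p\min(1,|\Psi_0|/W)+|\nabla\bb^*|.$$
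The first term is smaller than any prescribed power of $k$ off the set $\Omega$ of (b), if $D'=D$ and the exponent there is large. By (b), \eqref{lateral} and \eqref{balance},
$$\int_M|\nabla\Theta|\lesssim D\omega_0^{n-1}+D\sum_{T\ne T_0}L_Tw_T^{n-2}+k^2\ell\lesssim k^{1-\gamma}\log^{2n}k.$$
Proposition \ref{exact} now gives smooth metrics converging to $g_0$ in $C^\alpha$, each with an eigenfunction whose nodal set is regular and has measure at most $\lambda^{(1-\gamma)/2+o(1)}$. It remains to pass to a single metric.

\begin{lemma}\label{simple} Let $n\ge3$, and let $u$ be an eigenfunction of a smooth metric with eigenvalue $\lambda>0$. After an arbitrarily small smooth change of the metric, $u$ is still an eigenfunction with eigenvalue $\lambda$, and $\lambda$ is simple.
\end{lemma}

\begin{proof} We first arrange that $du\wedge d|\nabla u|^2\ne0$ on some open set $O$. If there is no such set, take a coordinate box in which $u$ is a coordinate, and a small divergence-free field $Y$ compactly supported in it with $Yu\not\equiv0$. Step 3 of Proposition \ref{exact} gives a metric that keeps the equation for $u$ and changes $|\nabla u|^2$ into $|\nabla u|^2+Yu$. This is no longer constant on the level sets of $u$ in the box.

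Let $v$ be another eigenfunction with eigenvalue $\lambda$, and suppose $dv\wedge du=0$ on $O$. Then locally $v=\phi(u)$, and $\phi''(u)|\nabla u|^2=\lambda(u\phi'(u)-\phi(u))$. This forces $\phi''=0$ and $\phi(u)=cu$, so $v=cu$ by unique continuation.

Thus, if $v$ is independent of $u$, the projection $Y=\Pi\nabla v$ onto $(\nabla u)^\perp$ is nonzero somewhere in $O$. Take a cutoff $\chi\ge0$ in $O$ that is positive at such a point, and put
$$B=\chi\Big(Y\otimes Y-\frac{|Y|^2}{n-1}\Pi\Big).$$
Then $B$ is traceless, $B\nabla u=0$ and $\int\langle B\nabla v,\nabla v\rangle>0$. The metrics $g(e^{-tB}\cdot,\cdot)$ preserve the volume form and $\nabla u$. By first order perturbation theory, $\lambda$ has smaller multiplicity for small $t\ne0$. Repeat finitely many times.
\end{proof}

Let $\mathcal O_j\subset\mathcal G^\alpha$ consist of the metrics with a simple eigenvalue $\lambda>j$ whose eigenfunction has $0$ as a regular value and satisfies $\Hn(Z)<\lambda^{(1-\gamma)/2+1/j}$.

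The set $\mathcal O_j$ is open. Indeed, a simple eigenvalue depends continuously on $g\in C^\alpha$. By the $C^{1,\alpha}$ estimate, its normalized eigenfunction depends continuously on $g$ in $C^1$, and hence so does the measure of a regular zero set.

The set $\mathcal O_j$ is also dense. Flattening a smooth metric in normal coordinates on a ball of radius $t$ changes it by $O(t^{2-\alpha})$ in $C^\alpha$, so the admissible metrics $g_0$ are dense. Each of them lies in the closure of $\mathcal O_j$, by our construction and Lemma \ref{simple}. Baire's theorem completes the proof. \qed

\section{The optimal exponent}

\subsection{The lower bound.} For a measurable uniformly elliptic metric, $u$ is continuous, and the heat kernel at time $1/\lambda$ is $\lesssim\lambda^{n/2}$ \cite{ar}. Evaluating $e^{\Delta/\lambda}u=e^{-1}u$ at a maximum point gives
$$e^{-1}\max u\lesssim\lambda^{n/2}\,|\{u>0\}|\,\max u.$$
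So $\{u>0\}$ has volume $\gtrsim\lambda^{-n/2}$, and likewise $\{u<0\}$. The isoperimetric inequality yields $\Hn(Z)\gtrsim\lambda^{(1-n)/2}$.

\subsection{Several layers of sinks.} In the previous section the drop by $e^{-D}$ around the root cost $D\omega_0^{n-1}$. We now let functions of nearly constant sign carry out this drop, in finitely many stages.

Let $n\ge5$, let $J$ be a large integer, and put $\varepsilon=6/J$ and $D_j=k^{j\varepsilon}$. For $1\le j<J$ define
$$R_j=10^j\omega_0,\qquad\kappa_j=\frac{D_{j+1}}{R_j},\qquad\ell_j=\frac{\omega_0}{D_{j+1}^2},\qquad W_j=\exp\big(-D_j-\kappa_j(r-R_j)_+\big).$$
For the last layer put
$$R_J=\infty,\qquad\kappa_J=k,\qquad\ell_J=k^{-n-1},\qquad W_J=e^{-D_J}.$$
For each $j$ build a tree with spacing $\ell_j$ and depth $D_j$ in $U_j=\{r\le5R_j\}$.

Choose $\alpha$ so small that replacing $\theta$ by $1$ changes each of the finitely many powers of $k$ below by a factor less than $k^{\varepsilon/2}$. Then \eqref{adm} holds for every tree, $\kappa_j\ge k$, and $\kappa_j\ell_j\to0$. Let $g$ and $\Psi_0$ be associated with these $J$ trees. Let $\bb_j=\widetilde W_j\bb_j^*$ be given by Lemma \ref{sink}, with $\ell'=\min(\ell_j/100,1/\max p)$. Put
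$$\Psi=(\Psi_0,\chi_1\bb_1,\dots,\chi_J\bb_J),$$
where $\chi_j$ equals $1$ for $r\le3R_j$ and $0$ for $r\ge4R_j$, and $\chi_J\equiv1$.

In the region $3R_j\le r\le4R_j$ we have $W_j\le e^{-2D_{j+1}}$ and $|\Psi|\gtrsim W_{j+1}=e^{-D_{j+1}}$, so the cutoff is harmless. The sinks of $\bb_j$ in the support of $\chi_j$ are covered by (a). Hence $\Psi$ is a quasimode.

\subsection{Counting.} At a given point, let $i$ maximize $W_i$ among the indices with $r\le3R_i$. Then $|\Psi|\gtrsim W_i$. We use the inequality
$$|\nabla\Theta|\le\frac{|\nabla\Psi-\Psi\nabla\log\widetilde W_i|}{|\Psi|}.$$
Up to terms smaller than any power of $k$, it gives
$$|\nabla\Theta|\lesssim\sum_j|\nabla\bb_j^*|+\sum_{j\ne i}(\kappa_i+\kappa_j)\min\Big(1,\frac{k^CW_j}{W_i}\Big)+(p+\kappa_i)\min\Big(1,\frac{|\Psi_0|}{W_i}\Big),$$
where the sums run over the $j$ with $r\le3R_j$. We integrate the three parts separately. The constants in $O(\varepsilon)$ below are absolute.

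\emph{The sinks.} For $j<J$, Lemma \ref{sink} gives the contribution $\kappa_j^2\ell_jR_j^n\lesssim\omega_0^{n-1}$. For $j=J$ it gives $k^2\ell_J=k^{1-n}$.

\emph{The interfaces.} A term of the second sum matters only if $|i-j|=1$, and only within distance $O(\log k/\kappa_{\min(i,j)})$ of the sphere where $W_i=W_j$. This sphere has radius $\sim\omega_0$, and $\kappa_i+\kappa_j\lesssim k^\varepsilon\kappa_{\min(i,j)}$. The total is $O(k^{\varepsilon}\omega_0^{n-1}\log k)$.

\emph{The tubes.} Since $W_i\ge e^{-D_J}$, fact (b) shows that only points belonging to some $T$ matter.

At points belonging to the root, $W_i=e^{-D_1}$ and $\kappa_i\le k^{2\varepsilon}p$. By (b), they contribute $O(k^{3\varepsilon}\omega_0^{n-1})$.

A point belonging to a segment of the $j$-th tree, $j<J$, has $r\le6R_j<R_{j+1}$. There $i\le j+1$ and $W_i\ge e^{-D_{j+1}}$. Moreover $p\gtrsim D_j/(\omega_0\log^2k)$, so $\kappa_i\le k^{3\varepsilon}p$. By (b) and \eqref{lateral}, this tree contributes at most
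$$k^{O(\varepsilon)}\,D_{j+1}\,\omega_0^n\,\ell_j^{-1}D_j^{2-n}=k^{O(\varepsilon)}\,\omega_0^{n-1}D_j^{5-n}\le k^{O(\varepsilon)}\omega_0^{n-1}.$$
This is where $n\ge5$ is needed.

On the last tree, $p\gtrsim D_J/\log^2k$ and $\kappa_i\lesssim kD_J$. Its contribution is at most
$$k^{1+O(\varepsilon)}\ell_J^{-1}D_J^{3-n}=k^{20-5n+O(\varepsilon)}\le k^{1-n+O(\varepsilon)}.$$

Altogether $\int|\nabla\Theta|\le k^{1-n+O(\varepsilon)}$. Since $J$ was arbitrary, Proposition \ref{exact}, Lemma \ref{simple} and the same Baire argument prove Theorem \ref{t2}. \qed

\section{Comments and conjectures}

\subsection{Heat content.} Let $\Omega$ be a nodal domain, and let $\mathsf p_t(x)$ be the probability that Brownian motion started at $x$ leaves $\Omega$ by time $t$. The first Dirichlet eigenvalue of $\Omega$ is $\lambda$, so
$$\int_\Omega\mathsf p_{1/\lambda}\ge(1-e^{-1})|\Omega|.$$
Steinerberger \cite{st} proposed the isoperimetric inequality $\int_\Omega\mathsf p_t\lesssim\sqrt t\,\Hn(\partial\Omega)$ for smooth metrics. Summed over the nodal domains of our eigenfunctions at $t=1/\lambda$, it would give $\Hn(Z)\gtrsim\lambda^{1/2}$. It therefore fails, even for nodal domains, on the manifolds of Theorem \ref{t1}.

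Our intermediate metrics are smooth and converge to $g_0$ in $C^\alpha$. So when $\gamma>0$, neither this inequality nor Logunov's theorem can hold for smooth metrics with a constant controlled by ellipticity and the $C^\alpha$ norm. In particular, Gaussian heat kernel bounds and $C^{1,\alpha}$ estimates alone cannot prove Yau's lower bound in dimension $n\ge4$.

\subsection{Low dimensions.} For $n=4$ and $\alpha\to0$, Theorem \ref{t1} approaches the exponent $-1/6$, while the lower bound has exponent $-3/2$. The factor $D_j^{5-n}$ above comes from spreading the sinks uniformly and from the rather crude estimate in Proposition \ref{exact}. We expect that it can be improved.

\begin{conjecture} Theorem \ref{t2} holds for $n=4$.
\end{conjecture}

For $n=3$ the gain $D^{3-n}$ disappears, and the construction gives no power saving.

\subsection{The critical regularity.} Theorem \ref{t1} covers all $\alpha<1-Cn^{-1/2}$, with $C$ absolute. The restriction comes from \eqref{balance}, where the large depth needed for thin tubes competes with the cost of the root. It would be interesting to determine, for each $n$, the exact H\"older exponent at which Yau's lower bound begins to hold.

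\end{document}
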